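\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\def\Escr{{\mathcal E}}
\def\Fscr{{\mathcal F}}
\def\Gscr{{\mathcal G}}
\def\Lscr{{\mathcal L}}
\def\Oscr{{\mathcal O}}
\def\Vscr{{\mathcal V}}
\def\Wscr{{\mathcal W}}
\def\ZZ{{\mathbb Z}}
\def\RR{{\mathbb R}}
\def\PP{{\mathbb P}}
\def\Gm{{\mathbb G}_m}
\def\mm{{\mathfrak m}}
\def\ida{{\mathfrak a}}
\def\quot{/\!\!/}
\def\uEnd{\mathcal{E}\mathit{nd}}
\def\Lotimes{\overset{L}{\otimes}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Tr}{Tr}
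\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\gr}{gr}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{lemmas}{Lemma}[subsection]
\newtheorem{propositions}[lemmas]{Proposition}
\newtheorem{theorems}[lemmas]{Theorem}
\newtheorem{corollarys}[lemmas]{Corollary}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}
\theoremstyle{definition}
\newtheorem*{introexample}{Example}

\title[Matrix invariants and crepant resolutions]{Matrix invariants, bundles on curves and non-commutative crepant resolutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
\v{S}penko and Van den Bergh showed that the ring of invariants of $m$
matrices of size $n\times n$ has a non-commutative crepant resolution if
a twist by a Brauer class is allowed. We determine exactly which Brauer
classes occur. In particular, for $m,n\ge 2$ there is an untwisted
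resolution if and only if $n=2$ and $m$ is even. We also determine, for
every rank, degree and genus $\ge 2$, whether the moduli space of
semistable bundles with fixed determinant on a curve has a
non-commutative crepant resolution. No assumption is made on the form of
the resolutions.
\end{abstract}
\maketitle

\section{Introduction}
Let $k$ be an algebraically closed field of characteristic zero. A
\emph{non-commutative crepant resolution} (NCCR) of a normal Gorenstein
domain $R$ is an algebra $\End_R(M)$, with $M$ reflexive, which is
Cohen-Macaulay and has finite global dimension \cite{VdB2}. In a
\emph{twisted} NCCR one replaces $\End_R(M)$ by an algebra which is only
required to be Azumaya in codimension one \cite{SVdB}. Such an algebra has
a \emph{class} in the Brauer group of the quotient field of $R$, and the
NCCRs are those whose class is zero. The distinction matters, since a
resolution with non-zero class is not even generically Morita equivalent
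to $R$. See \cite{VdB3} for a survey.

For $m,n\ge 2$ let
\[
Z_{m,n}=k[M_n(k)^{\oplus m}]^{\GL_n}
\]
be the ring of matrix invariants. \v{S}penko and Van den Bergh proved that
$Z_{m,n}$ always has a twisted NCCR, and that it has an NCCR if $n=2$ and
$m$ is even \cite[\S1.4.5]{SVdB}. The same singularities occur on moduli
spaces of vector bundles on curves. For rank two, trivial determinant and
even genus the resulting crepant resolution was studied by Sink and
Tevelev \cite{ST}. Twisted resolutions of this kind also underlie the
quasi-BPS categories of P\u{a}durariu and Toda \cite{PT1,PT2}, where
crepancy is obtained under an arithmetic condition on the twist.

All these resolutions are built from modules of covariants, and the
conditions under which they exist are sufficient conditions. This leaves
open whether the twist is forced by the singularity or only by the
construction. Does $Z_{m,n}$ have an NCCR? More generally, which Brauer
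classes are represented by twisted NCCRs? In this paper we answer both
questions.

Let $\beta$ be the class of the generic division algebra of degree $n$.
For $w\in\ZZ$ consider the condition
\begin{equation}
\label{eq:cond}
\gcd\Bigl(w+(m-1)\binom{n}{2},\,n\Bigr)=1.
\end{equation}
It says that $\gcd(w,n)=1$, except if $m$ is even and $n\equiv 2\bmod 4$,
in which case it says that $\gcd(w,n)=2$. We leave out $Z_{2,2}$, which is
a polynomial ring. Our first result is the following (this is Theorem
\ref{th:matrix}).

\begin{theoremA}
Assume $m,n\ge 2$ and $(m,n)\neq(2,2)$. The classes of the twisted NCCRs
of $Z_{m,n}$ are precisely the $w\beta$ with $w$ satisfying
\eqref{eq:cond}. In particular $Z_{m,n}$ has an NCCR if and only if $n=2$
and $m$ is even. The completion of $Z_{m,n}$ at the origin has a twisted
NCCR of class $w\beta$ for exactly the same values of $w$.
\end{theoremA}

For vector bundles we obtain the next result. It is part of Theorem
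\ref{th:bundles}, which also treats twisted resolutions.

\begin{theoremB}
Let $C$ be a smooth projective curve of genus $g\ge 2$ and let $L$ be a
line bundle of degree $d$ on $C$. The moduli space $\SU_C(r,L)$ of
semistable bundles of rank $r$ and determinant $L$ has an NCCR if and only
if
\begin{enumerate}
\item $\gcd(r,d)=1$, in which case it is smooth; or
\item $\gcd(r,d)=2$, $r\equiv 2\bmod 4$ and $g$ is even.
\end{enumerate}
\end{theoremB}

The existence statements in these theorems are applications of
\cite{SVdB}. What is new is the non-existence. The reason for it can be
seen in the smallest case.

\begin{introexample}
A general singular point of $\Spec Z_{3,2}$ is a direct sum
$E_1\oplus E_2$ of two one-dimensional representations. The transversal
singularity is the three-dimensional node $uv=xy$. If $I$ generates its
class group then the modules $I^j\oplus I^{j+1}$ (reflexive powers) give
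NCCRs. Moving along the singular locus we can exchange $E_1$ and $E_2$.
This sends $I^j$ to $I^{-j}$, so it preserves none of these modules. After
twisting by $\beta$ it sends $I^j$ to $I^{1-j}$, and then
$I^0\oplus I^1$ is preserved.
\end{introexample}

Here the transversal singularity has dimension three and existing methods
apply. There are obstructions to NCCRs for three-dimensional hypersurfaces
in \cite[Example A.1]{VdB1} and for complete intersections with small
singular locus in \cite{Dao}. An example of a ring with a twisted NCCR
but no NCCR is given in \cite[\S10]{SVdB}. In general, however, the
singular locus of $Z_{m,n}$ has large codimension, and no classification
of the NCCRs of the transversal singularities is available. So we need to
get information about a module $M$ of which we only know that it gives an
NCCR. This is provided by the following result (a combination of
Proposition \ref{prop:hyper} and Corollary \ref{cor:basis}).

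\begin{theoremC}
Let $A$ be a complete local normal Gorenstein domain containing $k$, and
let $Y\to\Spec A$ be a projective birational morphism with $Y$ regular and
$R\Gamma(Y,\Oscr_Y)=A$. Let $\Lambda=\End_A(M)$ be an NCCR.
\begin{enumerate}
\item If $f\in A$ is a non-zero non-unit whose zero scheme in $Y$ is
regular then $\Lambda/f\Lambda$ has finite global dimension.
\item If $U\subset\Spec A$ is a regular open subset whose complement is
covered by the zero sets of finitely many such $f$, then the
non-isomorphic indecomposable summands of $M$ form a basis of $K_0(U)$.
\end{enumerate}
\end{theoremC}

We apply this as follows. For a prime $p$ dividing $n$ we look at the
direct sums $E_1\oplus\cdots\oplus E_p$ of distinct simple representations
of dimension $n/p$. Transversally to this locus the singularity is toric
and it satisfies the hypotheses of Theorem C(2). A twisted NCCR of class
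$w\beta$ then gives a basis of $K_0(U)$ which is permuted by the cyclic
monodromy, twisted by $w$. Assume that $p$ divides the left hand side of
\eqref{eq:cond}. In \S\ref{sec:perm} we show by a constant term
computation that such a basis would force $p^2$ to divide $p!$. There is
one exception, with $p=2$, where a permuted basis can exist. We exclude it
in \S\ref{sec:segre} by a parity argument with graded modules.

The obstruction we obtain applies to the moduli spaces of representations
of any quiver. See Theorem \ref{th:obstruction}.

\section{Notations and conventions}
\label{sec:not}
Throughout $k$ is algebraically closed of characteristic zero, and all
rings are $k$-algebras. Cohen-Macaulay modules are maximal Cohen-Macaulay.
For a regular scheme $U$ we write $K_0(U)$ for the Grothendieck group of
coherent sheaves.

A twisted NCCR of a normal integral Gorenstein scheme $X$ is a coherent
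sheaf of $\Oscr_X$-algebras $\Lambda\neq 0$ which is Cohen-Macaulay, is
Azumaya in codimension one and has finite global dimension on affine open
sets. It is an NCCR if it is the endomorphism algebra of a reflexive
sheaf. On a regular open subset $\Lambda$ is locally free, and hence
Azumaya. If $\Lambda=\uEnd(M)$ then $M$ is locally free there as well
\cite[Thm 4.4]{AG}. The Brauer group of a regular integral noetherian
scheme embeds in that of its function field \cite{Gr}.

The global dimension of a finite algebra over a noetherian local ring is
the maximum of the projective dimensions of its simple modules. This has
the following standard consequence.

\begin{lemma}
\label{lem:bc}
Let $O\to A$ be a flat local homomorphism of noetherian local rings with
$\mm_OA=\mm_A$. If $\Lambda$ is a finite $O$-algebra of finite global
dimension then $\Lambda\otimes_OA$ has finite global dimension.
\end{lemma}
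\begin{proof}
Let $J$ be the radical of $\Lambda$. The ring $(\Lambda/J)\otimes_OA$ is
semisimple since we are in characteristic zero, and $J\otimes_OA$ is
nilpotent modulo $\mm_A$. So every simple $\Lambda\otimes_OA$-module is a
summand of $(\Lambda/J)\otimes_OA$. The latter has finite projective
dimension by flatness.
\end{proof}

\section{Comparison with a commutative resolution}
\label{sec:comp}
In this section $(A,\mm)$ is a complete local normal Gorenstein domain and
$\pi:Y\to\Spec A$ is a projective birational morphism, with $Y$ regular
and $R\Gamma(Y,\Oscr_Y)=A$. We fix an NCCR $\Lambda=\End_A(M)$. We call
$f\in\mm$ \emph{transversal} if $f\neq 0$ and the zero scheme of $f$ in
$Y$ is regular.

\subsection{Hypersurface sections}
The idea is to use the trace form to split $\Lambda$ off from an algebra
defined on $Y$. Compare \cite{StVdB}, where it is shown that the existence
of a twisted NCCR implies rational singularities.

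\begin{propositions}
\label{prop:hyper}
If $f$ is transversal then $\Lambda/f\Lambda$ has finite global dimension.
\end{propositions}
\begin{proof}
Choose a coefficient field of $A$ and a system of parameters containing
$f$. They give a power series ring $P\subset A$ over which $A$ is finite.
Since $\Lambda$ is Cohen-Macaulay it is free over $P$.

The sheaf $\pi^\ast M$ is a coherent left
$\Lambda\otimes_P\Oscr_Y$-module. Resolve it by modules
$\Lambda\otimes_P\Vscr$, with $\Vscr$ a vector bundle on $Y$. These are
themselves vector bundles, and since $Y$ is regular so is a sufficiently
high syzygy. Hence $\pi^\ast M$ has a bounded resolution $\Gscr$ by left
$\Lambda\otimes_P\Oscr_Y$-modules which are vector bundles on $Y$. The
dual complex $\Gscr^\vee$ consists of right $\Lambda$-modules.

Let $\check C(-)$ be the \v{C}ech complex for a finite affine covering of
$Y$, and put
\[
E=\check C(\Gscr\otimes_{\Oscr_Y}\Gscr^\vee)=\check C(\uEnd_Y(\Gscr)).
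\]
This is a complex of $\Lambda$-bimodules, and the action of $\Lambda$ on
$\Gscr$ gives a bimodule map $\Lambda\to E$. The supertrace
$\str:\uEnd_Y(\Gscr)\to\Oscr_Y$ is a map of complexes with
$\str(\lambda e)=\str(e\lambda)$ for $\lambda\in\Lambda$. Let $t$ be a
generator of the $A$-module $\Hom_P(A,P)\cong A$. We obtain maps of
complexes of bimodules
\begin{equation}
\label{eq:zigzag}
\Lambda\longrightarrow E\longrightarrow
\Hom_P(\Lambda,\check C(\Oscr_Y))
\overset{\sim}{\longleftarrow}\Hom_P(\Lambda,A)
\overset{t}{\longrightarrow}\Hom_P(\Lambda,P).
\end{equation}
The second one sends $e$ to $\lambda\mapsto\str(\lambda e)$. The third one
is a quasi-isomorphism since $R\Gamma(Y,\Oscr_Y)=A$ and $\Lambda$ is free
over $P$.

For $\lambda\in\Lambda$ the element
$\str(\lambda)\in\Gamma(Y,\Oscr_Y)=A$ can be computed at the generic
point, so it is the trace $\Tr(\lambda)$ of $\lambda$ on the generic fiber
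of $M$. Thus in the derived category the composition of \eqref{eq:zigzag}
is
\[
\Lambda\to\Hom_A(\Lambda,A)\overset{t}{\cong}\Hom_P(\Lambda,P),
\qquad \lambda\mapsto t(\Tr(-\,\lambda)).
\]
This is a map between reflexive modules which is an isomorphism in
codimension one. So it is an isomorphism.

We denote reduction modulo $f$ by a bar. All complexes in
\eqref{eq:zigzag} are bounded and $f$ acts injectively on their terms. So
we may reduce \eqref{eq:zigzag}, and we find that $\bar\Lambda$ is a
direct summand of
$\bar E=\check C(\bar\Gscr\otimes_{\Oscr_{\bar Y}}\bar\Gscr^\vee)$ in the
derived category of $\bar\Lambda$-bimodules.

Let $N$ be a simple right and $N'$ a simple left $\bar\Lambda$-module,
with resolutions $F$, $F'$ by finitely generated free
$\bar\Lambda$-modules. Then $F\otimes_{\bar\Lambda}F'$ is a direct
summand, in the derived category, of
\begin{equation}
\label{eq:tor}
F\otimes_{\bar\Lambda}\bar E\otimes_{\bar\Lambda}F'=
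\check C\bigl((F\otimes_{\bar\Lambda}\bar\Gscr)\otimes_{\Oscr_{\bar Y}}
(\bar\Gscr^\vee\otimes_{\bar\Lambda}F')\bigr).
\end{equation}
Since $\bar\Gscr=\bar\Lambda\Lotimes_\Lambda\Gscr$, the complex of vector
bundles $F\otimes_{\bar\Lambda}\bar\Gscr$ computes
$N\Lotimes_\Lambda\Gscr$. It has bounded cohomology because $\Lambda$ has
finite global dimension. The same holds for
$\bar\Gscr^\vee\otimes_{\bar\Lambda}F'$. As $\bar Y$ is regular both
complexes are perfect, so \eqref{eq:tor} has bounded cohomology.

We conclude that $\Tor_i^{\bar\Lambda}(N,N')=0$ for $i\gg 0$. There are
finitely many $N'$, so the minimal projective resolution of every $N$ is
finite.
\end{proof}

\subsection{The Grothendieck group}
We now lift projectives from the hypersurface sections, a device which is
also used in \cite[Example A.1]{VdB1}.

\begin{corollarys}
\label{cor:basis}
Let $U\subset\Spec A$ be a regular open subset whose complement is
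contained in $V(f_1)\cup\dots\cup V(f_s)$, with all $f_j$ transversal. Let
$M_1,\dots,M_l$ represent the isomorphism classes of indecomposable
summands of $M$. Then the classes $[M_i|_U]$, $i=1,\dots,l$, form a
$\ZZ$-basis of $K_0(U)$.
\end{corollarys}
\begin{proof}
The ring $\Lambda$ is semiperfect of finite global dimension. So the
Grothendieck group $K_0(\Lambda)$ of finitely generated right modules has
as basis the classes of the projectives $\Hom_A(M,M_i)$.

Since $M|_U$ is a vector bundle, $(-\otimes_\Lambda M)|_U$ identifies the
coherent sheaves on $U$ with the quotient of the category of finitely
generated $\Lambda$-modules by the modules supported outside $U$. Hence we
have a surjection $K_0(\Lambda)\to K_0(U)$ which sends $[\Hom_A(M,M_i)]$
to $[M_i|_U]$. Its kernel is generated by the classes of the modules
supported outside $U$, and we must show that these are zero.

Such a module is killed by a power of $f_1\cdots f_s$. Filtering it, we
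may assume that it is killed by some $f=f_j$. By Proposition
\ref{prop:hyper} it has a finite resolution by finitely generated
projective $\Lambda/f\Lambda$-modules. Idempotents lift, so each of these
has the form $Q/fQ$ with $Q$ projective over $\Lambda$. Finally
$[Q/fQ]=[Q]-[Q]=0$.
\end{proof}

\section{The formal case}
\label{sec:formal}
\subsection{Some toric singularities}
\label{sec:toric}
Let $\kappa\supset k$ be an algebraically closed field. We fix a prime $p$
and an integer $a\ge 1$ with $(p,a)\neq(2,1)$. Put
\[
S=\kappa[z^{(l)}_{ij}\mid 1\le i\neq j\le p,\ 1\le l\le a],
\qquad V=\Spec S.
\]
We grade $S$ by $\ZZ^p$, with $\deg z^{(l)}_{ij}=e_i-e_j$. This defines an
action of $T=\Gm^p$ on $V$ for which the diagonal $\Gm$ acts trivially.
Let $R=S^T$ and let $A$ be the completion of $R$ at the origin. The
variety $\Spec R$ is an affine Lawrence toric variety in the sense of
\cite{HS}.

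We think of $V$ as the space of representations of dimension
$(1,\dots,1)$ of the quiver with $a$ arrows $i\to j$ for all $i\neq j$.
Below $I$ runs through the non-empty proper subsets of $\{1,\dots,p\}$.
The locus $V^s$ of simple representations is the complement of the union
of the subspaces
\[
V_I=\{z^{(l)}_{ij}=0\text{ for all }i\in I,\ j\notin I\text{ and all }l\}.
\]
It is the inverse image of an open subset of $\Spec R$, over which it is a
$T/\Gm$-torsor. Let $U\subset\Spec A$ be the inverse image of this open
subset. It is regular.

The subspace $V_I$ has codimension $c=a|I|(p-|I|)\ge 2$, and its image in
$\Spec R$ has codimension $2c-1\ge 3$. Since the weights of $V$ add up to
zero, $R$ is Gorenstein. Being toric, it is normal with rational
singularities. We identify vector bundles on $U$ with their modules of
global sections, which are finitely generated reflexive $A$-modules.

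\begin{lemmas}
\label{lem:transversal}
The pair $(A,U)$ satisfies the hypotheses of Corollary \ref{cor:basis}.
\end{lemmas}
\begin{proof}
Let $V^\theta\subset V$ be the open set of representations generated at
the vertex $1$. It is both the stable and the semistable locus for a
suitable character of $T/\Gm$, and this torus acts freely on it. So
$Y_0=V^\theta/T$ is a projective resolution of $\Spec R$ \cite{King}. Put
\[
f_I=\sum_{i\in I,\ j\notin I}\ \sum_{l=1}^a z^{(l)}_{ij}z^{(l)}_{ji}\in R.
\]
This function vanishes on $V_I$. At a critical point of $f_I$ all arrows
between $I$ and its complement vanish, in both directions. Such a point is
not in $V^\theta$. Hence the zero scheme of $f_I$ in $Y_0$ is smooth. The
homomorphism $R\to A$ is regular, so $Y=Y_0\times_R A$ and the $f_I$ have
the required properties.
\end{proof}

Write $B=\ZZ[x_1^{\pm1},\dots,x_p^{\pm1}]$, graded by total degree. Let
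$\ida\subset B$ be the ideal generated by the elements
\[
D_I=\prod_{i\in I,\ j\notin I}(x_i-x_j)^a,
\]
and for $w\in\ZZ$ put $K^{(w)}=(B/\ida)_w$. A character $\chi\in\ZZ^p$
with $\sum_i\chi_i=0$ defines a line bundle $\Lscr_\chi$ on $U$.

\begin{lemmas}
\label{lem:K}
The assignment $x^\chi\mapsto[\Lscr_\chi]$ defines an isomorphism
$K^{(0)}\cong K_0(U)$.
\end{lemmas}
\begin{proof}
The noetherian $\ZZ^p$-graded ring $\hat S=S\otimes_RA$ has a unique
maximal graded ideal. It is generated by the regular sequence of all
variables, and the quotient is $\kappa$. So every finitely generated
graded $\hat S$-module has a finite minimal graded free resolution, and
the Grothendieck group of these modules is $B$.

For the same reason the graded modules over the coordinate ring $\hat S_I$
of $V_I\times_RA$ have finite graded free resolutions. By the Koszul
complex the class of $\hat S_I$ in $B$ is $D_I$, up to a unit. So by
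d\'evissage and localization the Grothendieck group of $T$-equivariant
coherent sheaves on $V^s\times_RA$ is $B/\ida$. The sheaves on $U$
correspond to those on which the diagonal $\Gm$ acts trivially.
\end{proof}

\subsection{Permutation bases}
\label{sec:perm}
Let $\sigma$ be the cyclic permutation $i\mapsto i+1\bmod p$. It acts on
$\ZZ^p$, on $B$ and on each $K^{(w)}$.

\begin{propositions}
\label{prop:perm}
Assume that $p$ divides $w$. If $p=2$, assume in addition that $a$ is
even. Then $K^{(w)}$ has no $\ZZ$-basis which is permuted by $\sigma$.
\end{propositions}
\begin{proof}
Put
\[
\Delta=\prod_{i<j}(x_i-x_j)^a\in\ida,\qquad
\nu=1+\sigma+\dots+\sigma^{p-1}.
\]
By our hypotheses $\sigma\Delta=\Delta$, and $p$ divides
$\deg\Delta=a\binom p2$. Multiplication by $x_1\cdots x_p$ commutes with
$\sigma$, so we may assume $w=\deg\Delta$.

Exactly one monomial in $B_w$ is fixed by $\sigma$. The others form orbits
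of length $p$. The coefficients of $\Delta$ are constant on orbits and
their sum is $\Delta(1,\dots,1)=0$. So the coefficient of the fixed
monomial is divisible by $p$, and therefore $\Delta=\nu y$ for some
$y\in B_w$.

Suppose that $K^{(w)}$ has a permuted basis. Then it is a direct sum of
copies of the trivial and the regular $\ZZ\langle\sigma\rangle$-module, so
on $K^{(w)}$ the kernel of $\nu$ equals the image of $1-\sigma$. The image
of $y$ in $K^{(w)}$ is killed by $\nu$. Hence $y=(1-\sigma)y'+h$ with
$y'\in B$ and $h\in\ida$, and we obtain
\begin{equation}
\label{eq:norm}
\Delta=\nu h,\qquad h\in\ida.
\end{equation}

We show that this is impossible. Let $\prec$ be a total ordering of
$\{1,\dots,p\}$. For $i\prec j$ we expand
\[
(x_i-x_j)^{-1}=\sum_{u\ge0}x_j^{u}x_i^{-u-1}.
\]
This embeds $B[\Delta^{-1}]$ in a ring of iterated Laurent series with
integer coefficients. Let $c_\prec:B[\Delta^{-1}]\to\ZZ$ be the constant
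term. Summing over all $p!$ orderings we define
\[
\phi:B\to\ZZ,\qquad \phi(b)=\sum_\prec c_\prec(b/\Delta).
\]
Clearly $\phi(\Delta)=p!$. Moreover $\phi(\sigma b)=\phi(b)$, since
$\sigma$ fixes $\Delta$ and permutes the orderings.

If $b=x^\chi D_I$ then $b/\Delta$ is, up to sign, a monomial divided by a
product of factors $x_i-x_j$ with $i,j$ both in $I$ or both outside $I$.
So $c_\prec(b/\Delta)$ depends only on the orderings induced on $I$ and on
its complement. Each such pair is induced by exactly $\binom{p}{|I|}$
orderings, and this number is divisible by $p$. Hence
$\phi(\ida)\subset p\ZZ$. Now \eqref{eq:norm} gives
$p!=p\,\phi(h)\in p^2\ZZ$, which is absurd.
\end{proof}

\subsection{Segre cones}
\label{sec:segre}
In this subsection $p=2$, so $a\ge 2$. We give the elements
$z^{(l)}_{12}z^{(l')}_{21}$ degree one. Then $R$ is the homogeneous
coordinate ring of the Segre embedding of $\PP^{a-1}\times\PP^{a-1}$, the
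ring $A$ equals $\prod_iR_i$, and $U$ is its punctured spectrum. We will
have to deal with automorphisms of $A$ which are neither graded nor
$\kappa$-linear. For this we use the following standard rigidity lemma.

\begin{lemmas}
\label{lem:rigid}
Let $F$ be an $A$-module with a complete separated filtration by
submodules $F=F^{i_0}\supset F^{i_0+1}\supset\cdots$ such that
$\mm F^i\subset F^{i+1}$. Assume that $H=\gr F$ is finitely generated over
$R=\gr A$ and that $\Ext^1_R(H,H)=0$. Then $F$ is isomorphic to the
completion $\hat H$.
\end{lemmas}
\begin{proof}
Split the filtration over $\kappa$, so that $F=\prod_iH_i$. The action of
$R$ takes the form $\rho_0+\rho_1+\cdots$. Here $\rho_0$ is the action on
$H$, and for homogeneous $b\in R$ the map $\rho_j(b)$ has degree
$\deg b+j$. If $j>0$ is minimal with $\rho_j\neq0$ then $\rho_j$ is a
derivation $R\to\End_\kappa(H)$ of degree $j$. It is inner since
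$\Ext^1_R(H,H)=0$. So we can remove it by conjugating with $1+u_j$, where
$u_j$ has degree $j$. The product of these substitutions converges to a
continuous $R$-linear isomorphism $F\cong\hat H$.
\end{proof}

\begin{propositions}
\label{prop:segre}
Let $w$ be odd and let $\gamma$ be any ring automorphism of $A$. Let $F$
be an indecomposable vector bundle on $U$ such that $\End_A(F)$ is
Cohen-Macaulay. Then $\gamma^\ast F\otimes\Lscr_{w(e_2-e_1)}$ is not
isomorphic to $F$.
\end{propositions}
\begin{proof}
An extension of reflexive $A$-modules splits if it splits on $U$. Since
$\dim A=2a-1\ge3$ we get
\[
\Ext^1_A(F,F)\subset H^1(U,\uEnd(F))=H^2_\mm(\End_A(F))=0.
\]
In characteristic zero a finitely generated module without
self-extensions over the completion of a connected graded noetherian
algebra is gradable \cite[Prop.\ 6.1]{KMV}. So $F=\hat H$ for a graded
reflexive $R$-module $H$, which is indecomposable and has
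$\Ext^1_R(H,H)=0$.

Let $\gamma_0$ be the graded automorphism of $R=\gr A$ induced by
$\gamma$. The filtration of $F$ by degree induces a filtration of
$\gamma^\ast F$ with associated graded module $\gamma_0^\ast H$. By Lemma
\ref{lem:rigid}, $\gamma^\ast F$ is the completion of $\gamma_0^\ast H$.

The line bundle $\Lscr_{w(e_2-e_1)}$ is the completion of a graded
$R$-module $J$ whose associated sheaf on
$\Proj R=\PP^{a-1}\times\PP^{a-1}$ is $\Oscr(w,0)$ or $\Oscr(0,w)$. Put
$H'=(\gamma_0^\ast H\otimes_RJ)^{\ast\ast}$ and suppose that
$\hat H'\cong\hat H$. Decompose an isomorphism and its inverse into
homogeneous components $\varphi_j$ and $\psi_j$. Then
$1_H=\sum_j\psi_{-j}\varphi_j$, and the sum is finite. The ring of degree
zero endomorphisms of $H$ is local, so some $\psi_{-j}\varphi_j$ is
invertible. As $H$ and $H'$ are torsion free of the same rank, $H'$ is
isomorphic to a shift of $H$.

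For a graded reflexive module $N\neq 0$ whose sheaf on
$\PP^{a-1}\times\PP^{a-1}$ has determinant $\Oscr(c,c')$, put
$s(N)=(c+c')/\rk N$. A shift changes $s$ by an even integer. The
automorphism of the scheme $\PP^{a-1}\times\PP^{a-1}$ induced by
$\gamma_0$ preserves the nef cone, so it permutes $\Oscr(1,0)$ and
$\Oscr(0,1)$. Hence $s(\gamma_0^\ast H)=s(H)$ and $s(H')=s(H)+w$. Since
$w$ is odd this is a contradiction.
\end{proof}

\subsection{Invariant resolutions}
We return to general $(p,a)\neq(2,1)$.

\begin{theorems}
\label{th:formal}
Let $\gamma$ be a ring automorphism of $A$ which preserves $U$ and
satisfies $\gamma^\ast\Lscr_\chi\cong\Lscr_{\sigma\chi}$ for all $\chi$.
Assume
\begin{equation}
\label{eq:bad}
w+a\binom p2\equiv0\pmod p.
\end{equation}
Then there is no NCCR $\End_A(M)$ such that
$\gamma^\ast M\otimes\Lscr_{w(e_2-e_1)}\cong M$ on $U$.
\end{theorems}
\begin{proof}
Suppose that $M$ exists, and consider the autoequivalence
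$\tau=\gamma^\ast(-)\otimes\Lscr_{w(e_2-e_1)}$ of the category of coherent
sheaves on $U$. By the Krull-Schmidt theorem $\tau$ permutes the
isomorphism classes $M_i$ of indecomposable summands of $M$. By Corollary
\ref{cor:basis} and Lemma \ref{lem:transversal} these form a basis of
$K_0(U)$.

Using Lemma \ref{lem:K} we identify $K_0(U)$ with $K^{(w)}$, by
$[\Lscr_\chi]\mapsto x_1^wx^\chi$. Then $\tau$ sends $x_1^wx^\chi$ to
$x_2^wx^{\sigma\chi}$, so it acts as $\sigma$. Thus $K^{(w)}$ has a basis
permuted by $\sigma$.

If $p$ is odd, or if $p=2$ and $a$ is even, then \eqref{eq:bad} says that
$p$ divides $w$. This contradicts Proposition \ref{prop:perm}.

If $p=2$ and $a$ is odd then $w$ is odd. Here
$K^{(w)}\cong\ZZ[x^{\pm1}]/(1-x)^a$ has rank $a$. The involution $\sigma$
permutes a basis with an odd number of elements, so it fixes one of them.
Hence $\tau M_i\cong M_i$ for some $i$. Since $\End_A(M_i)$ is a summand
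of $\End_A(M)$, this contradicts Proposition \ref{prop:segre}.
\end{proof}

\section{Moduli spaces}
\subsection{Generalities}
\label{sec:gen}
We consider a good quotient $q:W\to X=W\quot G$ of a smooth variety in one
of the following two situations.
\begin{enumerate}
\item[(Q)] $W$ is the space of $\theta$-semistable representations of a
quiver with a given dimension vector, and $G$ is the corresponding product
of general linear groups \cite{King}. We allow $\theta=0$.
\item[(C)] $X=\SU_C(r,L)$ for a curve $C$ of genus $g\ge2$. Here $W$ is
the usual subscheme of a Quot scheme parametrizing semistable bundles with
determinant $L$, and $G$ is a general linear group \cite{DN}.
\end{enumerate}
We recall some standard facts (see \cite{LP,Laszlo}). Over any
algebraically closed field containing $k$ the closed orbits correspond to
the polystable objects $E$. The stabilizer is $\Aut(E)$. The normal space
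to the orbit is $\Ext^1(E,E)$ in case (Q), and it is the kernel of the
trace map $\Ext^1(E,E)\to H^1(C,\Oscr_C)$ in case (C). The scalars
$\Gm\subset G$ act trivially on $W$. The stable locus $X^s$ is smooth and
its inverse image $W^s$ is a $G/\Gm$-torsor over it.

A $G$-equivariant sheaf has \emph{weight} $w$ if $t\in\Gm$ acts on it by
$t^w$. Sheaves of weight zero on $W^s$ are the same as sheaves on $X^s$.
The defining representation of $G$ gives an equivariant vector bundle
$\Vscr$ of weight one. We let $\beta\in\Br(X^s)$ be the class of
$\uEnd(\Vscr)$. If $\Escr$ is any non-zero equivariant vector bundle of
weight $w$ then $\uEnd(\Escr)$ has class $w\beta$. The converse also
holds.

\begin{lemmas}
\label{lem:twisted}
Let $X'$ be a connected noetherian scheme over $X^s$ and let $\Lambda$ be
an Azumaya algebra on $X'$ of class $w\beta$. Then
$\Lambda\cong\uEnd(\Escr)$ for an equivariant vector bundle $\Escr$ of
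weight $w$ on $W\times_XX'$.
\end{lemmas}
\begin{proof}
Put $\Vscr'=\Vscr^{\otimes w}$, using the dual if $w<0$. We have
$\Lambda\otimes\uEnd(\Vscr'^\vee)\cong\uEnd(\Fscr)$ for a vector bundle
$\Fscr$ on $X'$. By Morita theory the pullback of $\Fscr$ to $W\times_XX'$
has the form $\Escr\otimes\Vscr'^\vee$. This $\Escr$ is as required.
\end{proof}

\subsection{Monodromy}
\label{sec:mono}
Fix a prime $p$. In case (Q) assume that the dimension vector is
$p\alpha$, that there exist stable representations of dimension $\alpha$,
and that $a=-\langle\alpha,\alpha\rangle$ is positive, where
$\langle-,-\rangle$ is the Euler form. Let $\Theta$ be the variety of
$p$-tuples $(E_1,\dots,E_p)$ of distinct isomorphism classes of stable
representations of dimension $\alpha$.

In case (C) assume that $p$ divides $r$ and $d=\deg L$, and put
$a=(g-1)(r/p)^2$. Let $\Theta$ be the variety of $p$-tuples of distinct
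isomorphism classes of stable bundles of rank $r/p$ and degree $d/p$ with
$\bigotimes_i\det E_i\cong L$.

In both cases $\dim\Ext^1(E_i,E_j)=a$ for $i\neq j$, and $\Theta$ is
non-empty and irreducible. In case (C) this holds because $\Theta$ is open
in a fiber bundle with irreducible fibers over a product of $p-1$ copies
of $\Pic^{d/p}(C)$.

The symmetric group $S_p$ acts freely on $\Theta$, and its orbits are the
geometric fibers of the direct sum map $\Theta\to X$. Let $\xi$ be the
generic point of $\Theta$ and let $\eta$ be its image in $X$. Since we are
in characteristic zero, $k(\xi)/k(\eta)$ is a Galois extension with group
$S_p$.

\begin{theorems}
\label{th:obstruction}
Assume $(p,a)\neq(2,1)$ and $w+a\binom p2\equiv0\bmod p$. Then
$\Oscr_{X,\eta}$ has no twisted NCCR of class $w\beta$. The same holds for
any noetherian local ring $O$, flat over $\Oscr_{X,\eta}$, such that
$\mm_\eta O=\mm_O$ and $k(\xi)\otimes_{k(\eta)}O/\mm_O$ is a field.
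\end{theorems}
\begin{proof}
Let $\kappa$ be an algebraic closure of
$k(\xi)\otimes_{k(\eta)}O/\mm_O$. Let $A$ be the completion of the strict
henselization of $O$ with residue field $\kappa$. The $\kappa$-point $\xi$
of $\Theta$ gives stable objects $E_1,\dots,E_p$ over $\kappa$. The group
$\Gamma$ of automorphisms of $\kappa$ over $O/\mm_O$ acts on $A$ by
$O$-algebra automorphisms. By our hypothesis on $O$ it induces all
permutations of the isomorphism classes of the $E_i$.

\medskip
\emph{Step 1: $A$ is the ring of \S\ref{sec:toric}.}
Choose a closed point $x$ in the image of $\Theta$. The closed orbit above
$x$ has stabilizer $T=\Gm^p$, with the scalars embedded diagonally. Its
normal space is $N=N^T\oplus V_k$, where $V_k$ is the representation of
\S\ref{sec:toric}, taken over $k$. We have $\dim N^T=\dim\Theta$.

By Luna's slice theorem \cite{Luna} there is a smooth affine $T$-variety
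$W'$ with \'etale maps
\[
X\longleftarrow W'\quot T\longrightarrow N\quot T=N^T\times V_k\quot T
\]
such that the image of the first contains $x$, the pullback of $W$ along
the first is $G\times^TW'$, and the pullback of $N$ along the second is
$W'$. The image of the first map is open, so it contains $\eta$. As $A$ is
strictly henselian, $\Spec A\to X$ lifts to $W'\quot T$.

The closed orbit above the closed point of $\Spec A$ has stabilizer
$\Aut(\bigoplus_iE_i)\cong\Gm^p$. So it is given by a $T$-fixed point of
$W'$. Hence the closed point of $\Spec A$ maps to a point $\eta'$ of
$N^T\times\{0\}$. The closure of $\eta'$ has the same dimension as that of
$\eta$, which is $\dim\Theta$. So $\eta'$ is the generic point of
$N^T\times\{0\}$.

The ring $A$ is flat over the local ring of $N\quot T$ at $\eta'$, and
$\mm_{\eta'}A=\mm_A$. Choose a coefficient field $\kappa\subset A$
containing $k(\eta')=k(N^T)$. We obtain a map
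$R=\kappa\otimes_kk[V_k]^T\to A$. By flatness it induces an isomorphism
between the associated graded rings at the origin and at $\mm_A$. So $A$
is the completion of $R$, and
\begin{equation}
\label{eq:slice}
W_A:=W\times_X\Spec A\cong G\times^T\Spec\hat S,\qquad \hat S=S\otimes_RA.
\end{equation}
Stable points are those whose closed orbit has stabilizer $\Gm$, so $U$ is
the inverse image of $X^s$. In particular $\Gamma$ preserves $U$. By
faithful flatness $O$ is a normal Gorenstein domain, and the inverse image
$U_O$ of $X^s$ in $\Spec O$ is regular.

\medskip
\emph{Step 2: the action on line bundles.}
By \eqref{eq:slice} a $G$-equivariant line bundle on $W_A$ is the same as
an invertible graded $\hat S$-module. Such a module is free, since
$\hat S$ has a unique maximal graded ideal. So the equivariant line
bundles are the $\Oscr(\chi)$, $\chi\in\ZZ^p$, and $\chi$ is the character
by which $\Aut(\bigoplus_iE_i)=\prod_i\Aut(E_i)$ acts on the fiber at a
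$\kappa$-point of the closed orbit. If $\sum_i\chi_i=0$ then $\Oscr(\chi)$
descends to $\Lscr_\chi$ over $U$.

The group $\Gamma$ acts on $W_A$ through the second factor, commuting with
$G$. It permutes the factors $\Aut(E_i)$ as it permutes the $E_i$. Hence
we can choose $\gamma\in\Gamma$ such that
$\gamma^\ast\Oscr(\chi)\cong\Oscr(\sigma\chi)$ for all $\chi\in\ZZ^p$.

\medskip
\emph{Step 3: conclusion.}
Suppose that $\Lambda$ is a twisted NCCR of $O$ of class $w\beta$. Its
restriction to the regular scheme $U_O$ is an Azumaya algebra of class
$w\beta$. Write it as $\uEnd(\Escr)$ as in Lemma \ref{lem:twisted}. Let
$\Escr_A$ be the pullback of $\Escr$ to $W\times_XU$. Since $\gamma$ is
the identity on $O$ we have $\gamma^\ast\Escr_A\cong\Escr_A$.

The bundle $M=\Escr_A\otimes\Oscr(-we_1)$ has weight zero, so it is a
vector bundle on $U$. It satisfies
\[
\gamma^\ast M\otimes\Lscr_{w(e_2-e_1)}\cong
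\Escr_A\otimes\Oscr(-we_2)\otimes\Oscr(we_2-we_1)\cong M.
\]
The algebras $\End_A(M)$ and $\Lambda\otimes_OA$ are reflexive and agree
on $U$, so they are isomorphic. The second one is Cohen-Macaulay, and it
has finite global dimension by Lemma \ref{lem:bc}. Thus $\End_A(M)$ is an
NCCR. This contradicts Theorem \ref{th:formal}.
\end{proof}

In both applications below we use this through the following observation.

\begin{lemmas}
\label{lem:arith}
Assume $m,n\ge2$, $(m,n)\neq(2,2)$, and assume that \eqref{eq:cond} fails.
Then $n$ has a prime divisor $p$ such that $a=(m-1)(n/p)^2$ satisfies
$(p,a)\neq(2,1)$ and $w+a\binom p2\equiv0\bmod p$.
\end{lemmas}
\begin{proof}
Let $p$ be a prime dividing $n$ and $w+(m-1)\binom n2$. If $p$ is odd then
it divides both $\binom n2$ and $\binom p2$. If $p=2$ then
$\binom n2\equiv(n/2)^2\bmod2$. In either case
$(m-1)\binom n2\equiv a\binom p2\bmod p$. Finally $(p,a)=(2,1)$ only if
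$m=n=2$.
\end{proof}

\subsection{Matrix invariants}
\label{sec:matrix}
We are now in case (Q) for the quiver with one vertex and $m$ loops, with
$\theta=0$. So $W=M_n(k)^{\oplus m}$, $G=\GL_n$ and $X=\Spec Z_{m,n}$, and
$\beta$ is the class of the generic division algebra. We assume
$m,n\ge 2$ and $(m,n)\neq(2,2)$. Then $W-W^s$ has codimension
$(m-1)(n-1)\ge2$.

We recall what we need from \cite{SVdB}. Let
$\mathfrak t=\{y\in\RR^n\mid\sum_iy_i=0\}$ and let
$\rho=((n+1)/2-i)_{i=1,\dots,n}$. Let $\Pi\subset\mathfrak t$ be the
convex hull of the $S_n$-orbit of $m\rho$. It is defined by the
inequalities
\begin{equation}
\label{eq:ineq}
\sum_{i\in J}y_i\le\frac{m\,|J|\,(n-|J|)}2
\qquad(\emptyset\neq J\subsetneq\{1,\dots,n\}).
\end{equation}
It is half of the zonotope spanned by the weights of $W$. Let
$P_w\subset\mathfrak t$ be the set of $y$ with $y_i+w/n\in\ZZ$ for all
$i$. This is a coset of the root lattice in the weight lattice of
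$\SL_n$. The $\PGL_n$-representation $W$ is generic and quasi-symmetric in
the sense of \cite{SVdB}, and for it \cite[Thm 1.6.4]{SVdB} with
$\varepsilon=0$ reads as follows.

\begin{theorems}[\v{S}penko-Van den Bergh]
\label{th:svdb}
Assume that $P_w+\rho$ does not meet the boundary of $\Pi$. Let $\Omega$
be the direct sum of the irreducible $\SL_n$-representations whose highest
weight $\chi$ lies in $P_w$ and satisfies $\chi+\rho\in\Pi$. If
$\Omega\neq0$ then $(\End(\Omega)\otimes k[W])^{\PGL_n}$ is a twisted NCCR
of $Z_{m,n}$.
\end{theorems}

We regard $\Omega$ as a representation of $\GL_n$ of weight $w$. So this
twisted NCCR has class $w\beta$.

\begin{lemmas}
\label{lem:exist}
If \eqref{eq:cond} holds then the hypotheses of Theorem \ref{th:svdb} are
satisfied.
\end{lemmas}
\begin{proof}
Suppose that $y\in P_w+\rho$ gives equality in \eqref{eq:ineq} for some
$J$, and put $j=|J|$. We have $y_i\equiv-w/n+(n-1)/2\bmod\ZZ$ and
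$j(n-j)\equiv j(n-1)\bmod2$. It follows that
\[
j\Bigl(\frac wn+\frac{(m-1)(n-1)}2\Bigr)\in\ZZ.
\]
Since $0<j<n$ this contradicts \eqref{eq:cond}.

To see that $\Omega\neq0$ we may assume $0\le w<n$. Let $\chi$ be the
highest weight of $\wedge^wk^n$. The sum of the $j$ largest coordinates of
$\chi+\rho$ is
\[
\min(j,w)-\frac{jw}n+\frac{j(n-j)}2\le\frac{j(n-j)}n+\frac{j(n-j)}2
\le\frac{mj(n-j)}2.
\]
So $\chi+\rho\in\Pi$.
\end{proof}

\begin{theorems}
\label{th:matrix}
The class of any twisted NCCR of $Z_{m,n}$ is a multiple of $\beta$. For
$w\in\ZZ$ the following are equivalent.
\begin{enumerate}
\item Condition \eqref{eq:cond} holds.
\item $Z_{m,n}$ has a twisted NCCR of class $w\beta$.
\item The completion $\hat Z_{m,n}$ at the origin has a twisted NCCR of
class $w\beta$.
\end{enumerate}
In particular $Z_{m,n}$ and $\hat Z_{m,n}$ have an NCCR if and only if
$n=2$ and $m$ is even.
\end{theorems}
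\begin{proof}
The complement of $W^s$ in the affine space $W$ has codimension $\ge2$.
So $W^s$ has only constant units, $\Pic(W^s)=0$, and $\Br(W^s)=0$ by
purity \cite{Gr}. The exact sequence
\[
\Pic(W^s)\to\Pic(\PGL_n)\to\Br(X^s)\to\Br(W^s)
\]
of \cite[Prop.\ 6.10]{Sansuc} shows that $\Br(X^s)$ has order $n$. The
equivariant line bundles on $W^s$ are the powers of the determinant, so by
Lemma \ref{lem:twisted} the order of $\beta$ is $n$ as well. The class of
a twisted NCCR lies in $\Br(X^s)$, which proves the first assertion.

The implication (1)$\Rightarrow$(2) follows from Theorem \ref{th:svdb} and
Lemma \ref{lem:exist}, and (2)$\Rightarrow$(3) follows by completing.

For (3)$\Rightarrow$(1), assume that \eqref{eq:cond} fails. Choose $p$ as
in Lemma \ref{lem:arith}. We are in the situation of \S\ref{sec:mono} with
$\alpha=n/p$ and $a=(m-1)(n/p)^2$. Let $X'$ be the $p$-th power of
$M_{n/p}(k)^{\oplus m}\quot\GL_{n/p}$. It is a normal variety containing
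$\Theta$ as a dense open subset. The direct sum map $X'\to X$ is graded
and the inverse image of the origin is the origin. So this map is finite,
and its base change to $\hat X=\Spec\hat Z_{m,n}$ is the spectrum
$\hat X'$ of the completion of $k[X']$ at the origin. Since $X'$ is
normal, $\hat X'$ is integral.

Let $\hat\eta\in\hat X$ be the image of the generic point of $\hat X'$. It
lies over $\eta$. The fiber of $\hat X'$ over $\hat\eta$ is the spectrum
of $k(\xi)\otimes_{k(\eta)}k(\hat\eta)$, so this ring is a field. Moreover
$\hat\eta$ is the generic point of the inverse image of the closure of
$\eta$. The fibers of $\hat X\to X$ are reduced, so $\mm_\eta$ generates
the maximal ideal of $O=\Oscr_{\hat X,\hat\eta}$. By Theorem
\ref{th:obstruction} the localization $O$ of $\hat Z_{m,n}$ has no twisted
NCCR of class $w\beta$. So (3) fails.

Finally take $w=0$. If $n$ is odd then $n$ divides $\binom n2$, and if $n$
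is even then $n/2$ does. So \eqref{eq:cond} holds exactly when $n=2$ and
$m-1$ is odd.
\end{proof}

\subsection{Vector bundles on curves}
We are now in case (C). The variety $X=\SU_C(r,L)$ is normal and
Gorenstein \cite{DN}. Put
\[
n=\gcd(r,d),\qquad r_0=r/n,\qquad m=(g-1)r_0^2+1.
\]
If $n=1$ or $g=r=2$ then $X$ is smooth. We assume for the moment that we
are not in one of these cases. Then $m,n\ge2$ and $(m,n)\neq(2,2)$, and
$X-X^s$ has codimension $\ge 2$.

Let $\Fscr$ be the restriction of the universal bundle on $W\times C$ to
$W\times\{c\}$, for some $c\in C$. It has weight one and rank $r$. The
line bundle $\det\Fscr$ has weight $r$ and the determinant of cohomology
has weight $d+r(1-g)$. So there is an equivariant line bundle of weight
$n$, and $n\beta=0$.

We compare $X$ with $\Spec Z_{m,n}$. Let $E=\bigoplus_iE_i^{\oplus n_i}$
be a closed point of $X$, where the $E_i$ are distinct stable bundles of
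slope $d/r$. Their ranks have the form $s_ir_0$, with $\sum_in_is_i=n$.
Choose distinct simple representations $E'_i$ of the $m$-loop quiver, of
dimensions $s_i$, and put $E'=\bigoplus_iE_i'^{\oplus n_i}$. Both $E$ and
$E'$ have automorphism group $H=\prod_i\GL_{n_i}$, and through $E'$ we
view $H$ as a subgroup of $\GL_n$. We have
\[
\dim\Ext^1(E_i,E_j)=\delta_{ij}+(m-1)s_is_j=\dim\Ext^1(E'_i,E'_j).
\]
So the normal spaces $N$ at $E$ and $N'$ at $E'$ satisfy
$N'\cong N\oplus k^g$ as $H$-representations, with $H$ acting trivially on
$k^g$. The fiber of $\Fscr$ at $E$ is $(k^n)^{\oplus r_0}$ as an
$H$-representation.

\begin{lemmas}
\label{lem:global}
Assume \eqref{eq:cond} and let $\Omega$ be as in Theorem \ref{th:svdb}.
Let $\Wscr$ be an equivariant vector bundle of weight $w$ on $W$. Assume
that for every polystable $E$ the fiber $\Wscr_E$ and $\Omega$ have the
same irreducible constituents as $H$-representations. Then
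$\Lambda=(q_\ast\uEnd(\Wscr))^G$ is a twisted NCCR of $X$ of class
$w\beta$.
\end{lemmas}
\begin{proof}
The property of being a twisted NCCR can be checked on the completions at
closed points \cite[Prop.\ 3.3]{SVdB}. By the slice theorem the completion
of $\Lambda$ at $E$ is the completion at the origin of
$(\End(\Wscr_E)\otimes k[N])^H$. In the same way the completion at $E'$ of
the twisted NCCR in Theorem \ref{th:svdb} is that of
$(\End(\Omega)\otimes k[N'])^H$. The second algebra is obtained from the
first by a Morita equivalence and by adjoining $g$ central power series
variables. Since the second one is a twisted NCCR, so is the first.
\end{proof}

\begin{theorems}
\label{th:bundles}
\begin{enumerate}
\item Assume $n\ge2$ and $(g,r)\neq(2,2)$. If $\SU_C(r,L)$ has a twisted
NCCR of class $w\beta$ then \eqref{eq:cond} holds. The converse is true if
$n=r$ or $n=2$.
\item For all $g\ge 2$, $r$ and $d$, the variety $\SU_C(r,L)$ has an NCCR
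if and only if either $n=1$, or else $n=2$, $r\equiv2\bmod4$ and $g$ is
even.
\end{enumerate}
\end{theorems}
\begin{proof}
(1) If $p$ divides $n$ then $(g-1)(r/p)^2=(m-1)(n/p)^2$. So the first
assertion follows from Lemma \ref{lem:arith} and Theorem
\ref{th:obstruction}.

Now assume \eqref{eq:cond}. If $n=r$ then $\Fscr$ has rank $n$. We apply
Lemma \ref{lem:global} to the bundle associated to $\Fscr$ by the
representation $\Omega$ of $\GL_n$.

If $n=2$ then \eqref{eq:cond} says that $w\equiv m\bmod2$. Since
$2\beta=0$ we may assume $w=m-2$. Then $\Omega$ is the sum of the
$S^j(k^2)\otimes\det^{(m-2-j)/2}$ with $0\le j\le m-2$ and
$j\equiv m\bmod2$. These are exactly the irreducible constituents of
$(k^2)^{\otimes(m-2)}$. So Lemma \ref{lem:global} applies to
$\Wscr=\Fscr^{\otimes(m-2)}$.

(2) If $n=1$ or $g=r=2$ then $\Oscr_X$ is an NCCR, in agreement with the
statement. In the other cases an NCCR has class zero. For $w=0$ condition
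\eqref{eq:cond} says that $n=2$ and $m$ is even, and $m$ is even exactly
when $g$ is even and $r_0$ is odd. So by (1) the stated condition is
necessary.

Conversely, if it holds then $\Wscr=\Fscr^{\otimes(m-2)}$ has even weight.
After tensoring with an equivariant line bundle it descends to a vector
bundle on $X^s$. Let $M$ be its reflexive extension to $X$. Then the
twisted NCCR constructed in (1) is $\uEnd(M)$.
\end{proof}

For $2<n<r$ we do not know whether \eqref{eq:cond} is sufficient for the
existence of a twisted NCCR on all of $\SU_C(r,L)$. By the comparison
above such resolutions exist after completion at each closed point, but we
have not constructed a global bundle $\Wscr$. This does not affect part
(2).

\end{document}
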